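\documentclass[aps,groupedaddress,11pt,tightenlines,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}

\def\R{\mathbb{R}}
\def\d{\partial}
\def\les{\lesssim}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Pointwise decay and scattering for large radial solutions
\\of mass-subcritical Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that radial solutions of the defocusing Klein-Gordon equation in three dimensions, with compactly supported data of any size, decay like $t^{-3/2}$ and scatter for all powers $2<p\leq 7/3$. Scattering of large solutions was previously known from the mass-critical power $7/3$ upwards. A conformal change of the null coordinates produces an equation with monotone coefficients and a decreasing pseudo-energy. We remove the rest mass from this pseudo-energy by pairing the solution with its own translate by half a period. What remains is an approximate substitute for the pseudo-conformal law of the Schr\"odinger equation. The decay rate is exact and persists under small nonradial perturbations of the data.
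\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long-time behavior of real solutions of
\begin{equation}\label{eq:kg}
 \d_t^2\phi-\Delta\phi+\phi+f(\phi)=0,\qquad f(\phi)=|\phi|^{p-1}\phi,
\end{equation}
on $\R\times\R^3$. The equation conserves the positive energy
\begin{equation}\label{eq:energy}
 E=\int_{\R^3}\Bigl(\frac12|\d_t\phi|^2+\frac12|\nabla\phi|^2+\frac12\phi^2+F(\phi)\Bigr)dx,
 \qquad F(\phi)=\frac{|\phi|^{p+1}}{p+1},
\end{equation}
and for $1<p<5$ its solutions are global \cite{Joergens,GV-Cauchy}. Localized free waves decay like $t^{-3/2}$. If $\phi$ does the same, the potential $|\phi|^{p-1}$ decays like $t^{-\beta}$, where
\[ \beta:=\tfrac32(p-1). \]
For $p\leq5/3$ this is not integrable, and free asymptotics fail in general \cite{Glassey}. For larger $p$ one expects localized solutions to scatter, whatever their size.

For the cubic equation, decay and scattering of large solutions were established by Morawetz and Strauss \cite{MS}. Brenner \cite{Brenner} and Ginibre and Velo \cite{GV-decay} obtained scattering in the energy space for $7/3<p<5$, and Nakanishi \cite{Nak-crit,Nak-low} treated $p=5$ and the analogous range in one and two dimensions. The mass-critical power was reached by Killip, Stovall and Visan \cite{KSV} in two dimensions and by Cheng, Guo and Masaki \cite{CGM} in three and more, where for us it is $p=7/3$. Below this power the available theorems concern small data. Strauss \cite{Strauss} proved scattering for $p>2$, and Hayashi and Naumkin \cite{HN} went below $p=2$ in weighted spaces. We know of no scattering or sharp decay theorem for large data in three dimensions with $p<7/3$, with or without symmetry.

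The situation is different for the two limiting equations. For the nonlinear Schr\"odinger equation, the pseudo-conformal law \cite{GV-NLS} gives decay of large solutions directly. It leads to scattering in a weighted space for $p>2$ \cite{Tsutsumi} and in $L^2$ for $p>5/3$ \cite{TY}. For the massless wave equation, Bieli and Szpak \cite{BS} obtained sharp decay of large radial solutions from a conformal map of the null coordinates. They chose the map so that the coefficient of the transformed nonlinearity is monotone, which yields a decreasing pseudo-energy, and decay follows on transforming back. See \cite{BS2,Yang} for later results without symmetry. Equation \eqref{eq:kg} has neither a conformal nor a pseudo-conformal structure. We show that the strategy of \cite{BS} can nevertheless be carried out for it, below the mass-critical power.

\subsection*{The main result and the method}

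Let $2<p\leq7/3$, so that $3/2<\beta\leq2$. We prescribe radial data
\begin{equation}\label{eq:data}
 (\phi,\d_t\phi)|_{t=t_0}\in H^3\times H^2,\qquad\text{supported in } r=|x|\leq t_0-1,
\end{equation}
at a time $t_0\geq4$. By a time translation this covers all compactly supported radial data in $H^3\times H^2$. We prove that
\begin{equation}\label{eq:decay}
 |\phi(t,x)|\leq\frac{C}{t^{3/2}}\qquad\text{for } t\geq t_0,\ x\in\R^3,
\end{equation}
and that there is a finite energy solution $\phi_+$ of the free Klein-Gordon equation with
\begin{equation}\label{eq:scatter}
 \|(\phi-\phi_+)(t)\|_{H^1}+\|\d_t(\phi-\phi_+)(t)\|_{L^2}\leq\frac{C}{t^{\beta-1}}.
\end{equation}
The constants depend on $p$ and on the data. The rate in \eqref{eq:decay} is attained by every nonzero solution (Corollary~\ref{cor:decay}). Both estimates also hold for nonradial data close to any radial data (Corollary~\ref{cor:open}). We do not treat $5/3<p\leq2$, nor general nonradial data.

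We take logarithms of the null coordinates $t\pm r$ and rescale the field by the factor which the mass term dictates. This gives an equation on the hyperboloids $t^2-r^2=\tau^2$, familiar from Klainerman's work on small data \cite{Klainerman}. All of its coefficients are monotone, so there is a decreasing pseudo-energy $H$ as in \cite{BS}. By itself this gives no rate, because most of $H$ is rest mass, which is not dissipated. In the Schr\"odinger case one can subtract the conserved mass. For \eqref{eq:kg} the corresponding quantity, the wave action, is at best an adiabatic invariant \cite{Whitham}.

The new ingredient is an explicit expression $Q$ for the pseudo-energy in excess of the action. It is the symplectic pairing of the transformed solution at the times $\tau$ and $\tau+\pi$, corrected by an average of the potential energy. In the derivative of $Q$ the nonlinear terms cancel up to the error of the trapezoidal rule, which is cubic in the deviation from harmonic oscillation. For radial solutions with $p>2$, Morawetz estimates show that this error is of higher order than the excess itself. The excess then decays like $\tau^{-\beta}$, exactly as the pseudo-conformal law would predict. From there we reach \eqref{eq:decay} along the lines of \cite{Tsutsumi} and \cite{Klainerman}.

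\section{Conformal transformation}\label{sec:ct}

Since $f\in C^2$, the solution with data \eqref{eq:data} belongs to $C^j([t_0,\infty);H^{3-j})$ for $0\leq j\leq3$. It vanishes for $r>t-1$. Inside the light cone we put
\[ t+r=\tau e^{\rho},\qquad t-r=\tau e^{-\rho},\qquad w:=\tau^{3/2}\phi. \]
The map $(t,r)\mapsto(\log\tau,\rho)$ is conformal, because $dt^2-dr^2=\tau^2\bigl((d\log\tau)^2-d\rho^2\bigr)$. We regard $w(\tau,\cdot)$, for $\tau\geq t_0$, as a radial function on hyperbolic space. It vanishes for $\rho>\log\tau$. By the usual energy estimates on spacelike hypersurfaces, it has the same regularity in $\tau$ as $\phi$ has in $t$. With a dot for $\d_\tau$, equation \eqref{eq:kg} becomes
\begin{equation}\label{eq:w}
 \ddot w+w=\A w-\tau^{-\beta}f(w)=:y,\qquad
 \A:=\tau^{-2}A,\quad A:=\d_\rho^2+2\coth\rho\,\d_\rho+\tfrac34 .
\end{equation}
We use the abbreviations
\[ U:=|\phi|^{p-1}=\tau^{-\beta}|w|^{p-1},\qquad s:=\tau\rho . \]
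Thus $y=\A w-Uw$, and $s$ is the distance from the axis along the hyperboloid. Note that $s\leq r$ and $\tau\leq t$.

The symbols $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ refer to the measure $d\mu=\sinh^2\!\rho\,d\rho$. Constants implied by $\les$, $\simeq$ and $O(\cdot)$ may depend on $p$ and on the solution, but not on time.

For a radial function $g$ set $\psi=g\sinh\rho$, and denote $\d_\rho$ by a prime. Then $\psi(0)=0$ and $(Ag)\sinh\rho=\psi''-\psi/4$, so that
\begin{equation}\label{eq:Aforms}
 \ip{-Ag}{g}=\int_0^\infty\Bigl(\psi'^2+\frac{\psi^2}4\Bigr)d\rho,\qquad
 \|Ag\|^2=\int_0^\infty\Bigl(\psi''^2+\frac{\psi'^2}2+\frac{\psi^2}{16}\Bigr)d\rho .
\end{equation}
We measure first derivatives by the function
\[ [g]:=\tau^{-1}\bigl(|g'|+|g|\coth\rho\bigr). \]
From $1/\rho\leq\coth\rho\leq1+1/\rho$ and Hardy's inequality we get
\begin{equation}\label{eq:bracket}
 [g]\sinh\rho\simeq\tau^{-1}\bigl(|\psi'|+|\psi|\coth\rho\bigr),\qquad
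 |g|\leq s\,[g],\qquad \|[g]\|^2\simeq\ip{-\A g}{g}.
\end{equation}

\section{Evolution of the pseudo-energy}\label{sec:pe}

Define
\[ K:=\tfrac12\ip{-\A w}{w},\qquad P:=\tau^{-\beta}\int F(w)\,d\mu,\qquad M:=K+P . \]
The coefficients $\tau^{-2}$ and $\tau^{-\beta}$ in \eqref{eq:w} are decreasing. Consequently the pseudo-energy $H:=\frac12\|\dot w\|^2+\frac12\|w\|^2+M$ satisfies
\begin{equation}\label{eq:H}
 \dot H=-\frac{2K+\beta P}{\tau}\leq0,
\end{equation}
and $\|w\|$, $\|\dot w\|$ and $M$ are bounded. We also need the higher order energy
\[ Z:=\tfrac12\bigl(\|\A\dot w\|^2+\|\A w\|^2+\ip{-\A^2w}{\A w}\bigr). \]
Up to the factor $\tau^{-4}$, this is the linear pseudo-energy of $Aw$. Commuting \eqref{eq:w} with $A$ therefore gives
\begin{equation}\label{eq:Z}
 \frac{d}{d\tau}(\tau^4Z)\leq\tau^{-\beta}\int|Af(w)|\,|A\dot w|\,d\mu .
\end{equation}
These quantities control the solution pointwise.

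\begin{Lemma}\label{lem:pt}
For $\tau\geq t_0$ and $\rho>0$,
\begin{align}
 |\phi|&\les\min\bigl\{K^{1/2}s^{-1/2},\ K^{1/4}s^{-1},\ (KZ)^{1/4}\bigr\},\label{eq:pt1}\\
 \tau^{-5/2}\bigl(|w'|+|w|\bigr)&\les(K+Z)^{1/2}s^{-1/2}(1+s)^{-1/2}.\label{eq:pt2}
\end{align}
Moreover $\|Uw\|^2\les K^\beta$.
\end{Lemma}

\begin{proof}
Let $\psi=w\sinh\rho$, and write $|\cdot|_2$ for the norm of $L^2(d\rho)$. By \eqref{eq:Aforms} and \eqref{eq:H},
\[ |\psi|_2\les1,\qquad|\psi'|_2\les\tau K^{1/2},\qquad|\psi''|_2\les\tau^2Z^{1/2}. \]
Since $|\phi|\leq\tau^{-1/2}|\psi|/s$, the three bounds in \eqref{eq:pt1} follow from
\[ \psi^2\leq\rho|\psi'|_2^2,\qquad\psi^2\leq2|\psi|_2|\psi'|_2,\qquad\psi^2\leq2\rho^2|\psi'|_2|\psi''|_2 . \]

Next let $\zeta=w'\sinh\rho=\psi'-\psi\coth\rho$. This function vanishes at $\rho=0$ and satisfies $\zeta'+\zeta\coth\rho=\psi''-\psi$. Squaring and integrating by parts shows that $|\zeta'|_2\leq|\psi''-\psi|_2$. Hence $\zeta$ and $\psi$ both have norm $O(\tau K^{1/2})$, and their derivatives have norm $O(\tau^2Z^{1/2})$. The first two inequalities of the last display, applied to $\zeta$ and $\psi$, give
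\[ |\zeta|+|\psi|\les\tau^{3/2}(K+Z)^{1/2}\min\{s^{1/2},1\}, \]
and \eqref{eq:pt2} follows.

Finally, the first two bounds in \eqref{eq:pt1} coincide at $s=K^{-1/2}$. As $2<p<3$, they imply $sU\les K^{(\beta-1)/2}$. Now use $|Uw|\leq sU\,[w]$.
\end{proof}

Were it not for the right-hand side of \eqref{eq:w}, the function
\[ \widetilde w(\tau):=-w(\tau+\pi) \]
would coincide with $w$. We put $\delta:=\widetilde w-w$ and $\overline M(\tau):=\pi^{-1}\int_\tau^{\tau+\pi}M$, and define
\begin{equation}\label{eq:Q}
 Q:=\frac1{2\pi}\Bigl(\ip{\dot w}{\widetilde w}-\ip{w}{\d_\tau\widetilde w}-(p-1)\int_\tau^{\tau+\pi}P\Bigr).
\end{equation}
The next proposition says that $Q$ has the size of $\overline M$ and evolves like $H$.

\begin{Prop}\label{prop:Q}
Let $m(\tau):=\sup_{[\tau,\tau+\pi]}(Z+K^\beta)$. Then
\begin{equation}\label{eq:Qprop}
 Q=\overline M+O(m),\qquad \dot Q=-\frac{2K+\beta P}{\tau}+R,
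\end{equation}
where
\begin{equation}\label{eq:R}
 |R|\les\frac m\tau+\frac M{\tau^2}+\int\bigl(U(\tau)+U(\tau+\pi)\bigr)\,\delta^2\,d\mu .
\end{equation}
\end{Prop}

\begin{proof}
Variation of constants in \eqref{eq:w} gives, for $0\leq\theta\leq\pi$,
\begin{equation}\label{eq:voc}
 w(\tau+\theta)=w(\tau)\cos\theta+\dot w(\tau)\sin\theta+e_\theta,\qquad
 e_\theta=\int_0^\theta\sin(\theta-\theta')\,y(\tau+\theta')\,d\theta'.
\end{equation}
In particular
\begin{equation}\label{eq:delta}
 \delta=-\int_0^\pi y(\tau+\theta)\sin\theta\,d\theta,\qquad
 \dot\delta=\int_0^\pi y(\tau+\theta)\cos\theta\,d\theta .
\end{equation}
By Lemma~\ref{lem:pt}, the norms of $\A w$, $Uw$ and $y$ on $[\tau,\tau+\pi]$ are $O(m^{1/2})$. So are those of $e_\theta$ and $\delta$.

Let $W:=\ip{\dot w}{\widetilde w}-\ip{w}{\d_\tau\widetilde w}=\ip{\dot w}{\delta}-\ip{w}{\dot\delta}$. From \eqref{eq:voc}, \eqref{eq:delta} and $-\ip{w}{y}=2K+(p+1)P$ we find
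\[ W=-\int_0^\pi\ip{w(\tau+\theta)-e_\theta}{y(\tau+\theta)}\,d\theta
   =\int_\tau^{\tau+\pi}\bigl(2K+(p+1)P\bigr)+O(m). \]
This is the first assertion.

Now write $\kappa=\tau^{-\beta}$ and $\widetilde\kappa=(\tau+\pi)^{-\beta}$. Since $f$ is odd, $\widetilde w$ solves \eqref{eq:w} with the coefficients evaluated at $\tau+\pi$. Therefore
\begin{equation}\label{eq:Wdot}
 \dot W=\Bigl(1-\frac{\tau^2}{(\tau+\pi)^2}\Bigr)\ip{\A w}{\widetilde w}
 +\widetilde\kappa\int\bigl(wf(\widetilde w)-\widetilde wf(w)\bigr)d\mu
 +\Bigl(\frac{\widetilde\kappa}{\kappa}-1\Bigr)\ip{Uw}{\widetilde w}.
\end{equation}
Here $\ip{\A w}{\widetilde w}=-2K+O(m)$ and $\ip{Uw}{\widetilde w}=(p+1)P+O(m)$. For the middle term we use the identity
\[ af(b)-bf(a)=(p-1)\bigl(F(b)-F(a)\bigr)+\Theta(a,b), \]
in which
\[ \Theta(a,b)=2\int_a^bf-(b-a)\bigl(f(a)+f(b)\bigr) \]
is twice the error of the trapezoidal rule. It satisfies
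\[ |\Theta(a,b)|\les(|a|+|b|)^{p-2}|b-a|^3\les\bigl(|a|^{p-1}+|b|^{p-1}\bigr)(b-a)^2 . \]
The middle term of \eqref{eq:Wdot} thus equals
\[ (p-1)\Bigl(P(\tau+\pi)-\frac{\widetilde\kappa}\kappa P(\tau)\Bigr)+\widetilde\kappa\int\Theta(w,\widetilde w)\,d\mu . \]
Collecting terms, we obtain
\[ 2\pi\dot Q=\Bigl(1-\frac{\tau^2}{(\tau+\pi)^2}\Bigr)\bigl(-2K+O(m)\bigr)
 +\Bigl(\frac{\widetilde\kappa}\kappa-1\Bigr)\bigl(2P+O(m)\bigr)+\widetilde\kappa\int\Theta(w,\widetilde w)\,d\mu . \]
The two prefactors are $2\pi/\tau+O(\tau^{-2})$ and $-\beta\pi/\tau+O(\tau^{-2})$, which completes the proof.
\end{proof}

\section{Estimates near the axis}\label{sec:loc}

The last term of \eqref{eq:R} and the right-hand side of \eqref{eq:Z} come without a factor $1/\tau$. To bound their time integrals we use that $U$ is concentrated near the axis, and that waves do not stay there.

Fix $T\geq t_0$ and let $I=[T,3T]$. Double integrals are taken over $I\times(0,\infty)$ with respect to $d\mu\,d\tau$. Define
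\[ \|g\|_*^2:=\sup_{a>0}\frac1{Ta}\iint_{\rho\leq a}g^2 . \]
A nonincreasing integrable function $k\geq0$ on $(0,\infty)$ is a superposition of characteristic functions of intervals $(0,Ta]$. Since $k(s)\leq k(T\rho)$ for $\tau\in I$, it follows that
\begin{equation}\label{eq:weight}
 \iint k(s)\,|g_1g_2|\leq\iint k(T\rho)\,|g_1g_2|\leq\|k\|_{L^1}\|g_1\|_*\|g_2\|_* .
\end{equation}
Let $\vartheta(\rho)$ be a cutoff which equals $1$ for $\rho\leq a$, vanishes for $\rho\geq2a$, and satisfies $|\vartheta'|\les1/\rho$. An integration by parts gives
\begin{equation}\label{eq:ibp}
 \Bigl|\int\vartheta\,g_1\,\A g_2\,d\mu\Bigr|\les\int_{\rho\leq2a}[g_1][g_2]\,d\mu .
\end{equation}
Taking $g_1=\A w$ and $g_2=w$ we obtain
\begin{equation}\label{eq:interp}
 \|\A w\|_*^2\les\|[w]\|_*\,\|[\A w]\|_* .
\end{equation}

The next lemma is a Morawetz estimate, with a multiplier that is standard in local energy estimates (see \cite{MetSog}). For the nonlinear equation it uses that the coefficient of the nonlinearity is monotone in $\rho$ as well as in $\tau$.

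\begin{Lemma}\label{lem:mor}
Let $g\in C(I;H^1)\cap C^1(I;L^2)$ be a radial solution of $\ddot g+g-\A g=h$ with bounded support, where $h\in C(I;L^2)$. Put
\[ B:=\sup_I\bigl(\|\dot g\|+\|[g]\|\bigr)\|[g]\|+\iint|h|\,[g]. \]
Then $\|[g]\|_*^2\les B$ and $\|\dot g\|_*^2\les B+\|g\|_*^2$. For $g=w$ the first inequality holds without the integral in $B$.
\end{Lemma}

\begin{proof}
The identities below hold for smooth solutions and extend by approximation. For $a\geq1$ we simply have $(Ta)^{-1}\iint[g]^2\leq2\sup_I\|[g]\|^2$. So let $a<1$, and set
\[ \psi=g\sinh\rho,\qquad b=\frac{\rho}{\rho+a},\qquad X\psi=b\psi'+\tfrac12b'\psi . \]
The operator $X$ is antisymmetric on $L^2(d\rho)$, and $|X\psi|\les\tau[g]\sinh\rho$ by \eqref{eq:bracket}. The equation for $g$ gives
\begin{equation}\label{eq:mor}
 \frac d{d\tau}\int\dot\psi\,X\psi\,d\rho
 =-\tau^{-2}\int\Bigl(b'\psi'^2-\frac14b'''\psi^2\Bigr)d\rho+\int h\sinh\rho\;X\psi\,d\rho .
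\end{equation}
We have $b'=a(\rho+a)^{-2}$ and $b'''=6a(\rho+a)^{-4}$. Hardy's inequality
\[ \int\frac{\psi^2}{(\rho+a)^{4}}\,d\rho\leq\frac49\int\frac{\psi'^2}{(\rho+a)^{2}}\,d\rho \]
shows that the first integral on the right of \eqref{eq:mor} is at least
\[ \frac13\int b'\psi'^2\,d\rho\geq\frac1{12a}\int_0^a\psi'^2\,d\rho\gtrsim\frac{\tau^2}a\int_{\rho\leq a}[g]^2\,d\mu . \]
In the last step we used Hardy's inequality on $(0,a)$. Integrating \eqref{eq:mor} over $I$ and dividing by $T$ proves $\|[g]\|_*^2\les B$.

If $g=w$, then $h\sinh\rho=-cf(\psi)$ with $c=\tau^{-\beta}(\sinh\rho)^{1-p}$. The last term of \eqref{eq:mor} is then
\[ -\int\Bigl(\Bigl(\frac12-\frac1{p+1}\Bigr)cb'-\frac{c'b}{p+1}\Bigr)|\psi|^{p+1}\,d\rho\leq0, \]
and it can be dropped.

For the second inequality, integrate
\[ \frac d{d\tau}\int\vartheta g\dot g\,d\mu=\int\vartheta\dot g^2\,d\mu+\int\vartheta g\,(\A g-g+h)\,d\mu \]
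over $I$ and divide by $Ta$. Now apply \eqref{eq:ibp}, the bound $\vartheta|g|\les Ta\,[g]$, and the first inequality.
\end{proof}

We will apply \eqref{eq:weight} with two weights. Let
\[ k(\sigma):=\sup\{U(\tau,\rho):\tau\in I,\ \tau\rho\geq\sigma\},\qquad
   \lambda_T(\sigma):=\sup\{|\phi(t,r)|:t\geq T,\ r\geq\sigma\}, \]
and $k_1(\sigma):=\lambda_T(\sigma)^{p-2}\sigma^{-1/2}(1+\sigma)^{-1/2}$. All three functions are nonincreasing. Put
\[ \alpha:=\|k\|_{L^1},\qquad\gamma:=\|k_1\|_{L^1}. \]

\begin{Lemma}\label{lem:alpha}
The numbers $\alpha$ and $\gamma$ are bounded and tend to zero as $T\to\infty$. Moreover $\alpha\les\sup_IK^{(\beta-1)/2}$.
\end{Lemma}

\begin{proof}
Conservation of \eqref{eq:energy} and the radial Sobolev inequality give
\begin{equation}\label{eq:strauss}
 |\phi(t,r)|\les r^{-1/2}(1+r)^{-1/2}.
\end{equation}
Fix $0<r_1<r_2$. On $[r_1,r_2]$ the function $\phi(t,\cdot)$ is bounded in $H^1$ and Lipschitz in $t$ with values in $L^2$. Hence $\phi$ is uniformly continuous on $[t_0,\infty)\times[r_1,r_2]$. Morawetz's estimate \cite{Morawetz,MS} states that
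\[ \int_{t_0}^\infty\!\!\int_{\R^3}\frac{|\phi|^{p+1}}{|x|}\,dx\,dt\les E, \]
so $\phi(t,\cdot)\to0$ uniformly on $[r_1,r_2]$. Together with \eqref{eq:strauss} this shows that $\lambda_T(\sigma)\to0$ for every $\sigma>0$, and that $\lambda_T(\sigma)\les\sigma^{-1/2}(1+\sigma)^{-1/2}$.

Since $s\leq r$ and $\tau\leq t$, we have $k\leq\lambda_T^{p-1}$. As $2<p<3$, the first statement follows by dominated convergence. The second follows by integrating the $(p-1)$-th power of the minimum of the first two bounds in \eqref{eq:pt1}.
\end{proof}

\begin{Prop}\label{prop:loc}
Let
\[ G_I:=\sup_I(K+Z),\qquad n:=\|[w]\|_*,\qquad N:=n^{1/2}G_I^{1/4}+\alpha n . \]
Then $n\les\sup_IK^{1/4}$ and $\|y\|_*\les N$. For all $\tau\in I$,
\begin{equation}\label{eq:Zblock}
 Z(\tau)\leq\Bigl(\frac T\tau\Bigr)^4Z(T)+C\bigl(\alpha N+\gamma nG_I^{1/2}\bigr)\bigl(N+G_I^{1/2}\bigr).
\end{equation}
\end{Prop}

\begin{proof}
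The bound on $n$ follows from the last part of Lemma~\ref{lem:mor}, because $\|\dot w\|$ and $K$ are bounded. In particular $n\les1$.

The function $g=T^{-2}Aw$ is comparable to $\A w$ on $I$. It solves the equation of Lemma~\ref{lem:mor} with $h=-\tau^{-\beta}T^{-2}Af(w)$. Thus $\|[g]\|_*$ is finite, and so is $\|g\|_*$ by \eqref{eq:interp}. We have
\[ Af(w)=f'(w)Aw+f''(w)w'^2+\tfrac34\bigl(f(w)-wf'(w)\bigr), \]
where the primes on $f$ denote derivatives in its argument. Using $\tau^{-\beta}|w|^{p-2}=\tau^{-3/2}|\phi|^{p-2}$ and \eqref{eq:pt2}, we get
\[ |h|\les k(s)\,|g|+G_I^{1/2}k_1(s)\,[w]. \]
By \eqref{eq:weight}, for every function $\xi$,
\begin{equation}\label{eq:dual}
 \iint|h\xi|\les S\|\xi\|_*,\qquad S:=\alpha\|g\|_*+\gamma nG_I^{1/2}.
\end{equation}

Lemma~\ref{lem:mor} now yields $\|[g]\|_*^2\les G_I+S\|[g]\|_*$, and hence $\|[g]\|_*\les G_I^{1/2}+S$. Inserting this in \eqref{eq:interp} gives
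\[ \|g\|_*^2\les n\bigl(G_I^{1/2}+\alpha\|g\|_*\bigr), \]
so $\|g\|_*\les N$. Since $|Uw|\leq sk(s)[w]\leq\alpha[w]$, we also have $\|y\|_*\les N$.

Finally, $S\les\alpha N+\gamma nG_I^{1/2}\les N+G_I^{1/2}$. The second inequality of Lemma~\ref{lem:mor} then gives $\|\dot g\|_*\les N+G_I^{1/2}$. To obtain \eqref{eq:Zblock}, integrate \eqref{eq:Z} and apply \eqref{eq:dual} with $\xi=\dot g$.
\end{proof}

\section{Boundedness}

We can now show that the rescaled excess of the pseudo-energy stays bounded.

\begin{Theorem}\label{thm:bound}
Let $2<p\leq7/3$, and let $\phi$ be the solution of \eqref{eq:kg} with radial data \eqref{eq:data}. Then $\tau^\beta(K+Z+\overline M)$ is bounded for $\tau\geq t_0$.
\end{Theorem}

\begin{proof}
\emph{Step 1: decay without a rate.} Since $K$ and $n$ are bounded, \eqref{eq:Zblock} and Lemma~\ref{lem:alpha} give
\[ Z(\tau)\leq(T/\tau)^4Z(T)+o(1)\bigl(1+\sup\nolimits_IZ\bigr),\qquad\tau\in I, \]
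as $T\to\infty$. For large $T$ we first deduce $\sup_IZ\leq2Z(T)+o(1)$, and then $Z(3T)\leq\frac12Z(T)+o(1)$. Hence $Z\to0$.

It follows that $K\leq\frac12\|w\|\|\A w\|\to0$. Then $\sup_\rho U\to0$ by \eqref{eq:pt1}, and so $P\leq\|w\|^2\sup_\rho U\to0$. Therefore
\[ G(T):=\sup_{\tau\geq T}\bigl(K+Z+\overline M\bigr) \]
decreases to zero. From now on $T$ is so large that $G=G(T)\leq1$. We set
\[ Q^*(T):=\sup_{\tau\geq T}\max\{Q,0\},\qquad Z^*(T):=\sup_{\tau\geq T}Z,\qquad
   \varepsilon:=\min\Bigl\{\frac{2\beta-3}4,\frac18\Bigr\}>0 . \]
For $\tau\geq T$ we have $m(\tau)\leq Z^*(T)+G^{1+\varepsilon}$.

\emph{Step 2: $G$ is comparable to $Q^*+Z^*$.} Proposition~\ref{prop:Q} gives $Q^*+Z^*\les G$, and also
\[ \overline M(\tau)\les Q^*+Z^*+G^{1+\varepsilon}\qquad\text{for }\tau\geq T . \]
To pass from the average of $K$ to $K$ itself, multiply \eqref{eq:voc} by $\cos\theta$ and integrate:
\[ \frac\pi2\,w(\tau)=\int_0^\pi\bigl(w(\tau+\theta)-e_\theta\bigr)\cos\theta\,d\theta . \]
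By \eqref{eq:bracket} this implies $K(\tau)\les\overline M(\tau)+\sup_{[\tau,\tau+\pi]}\|[y]\|^2$. Moreover $[y]\leq[\A w]+pU[w]$, and $U^2\les G^{p-1}$ by \eqref{eq:pt1}. Thus $\|[y]\|^2\les Z^*+G^p$.

Altogether $G\les Q^*+Z^*+G^{1+\varepsilon}$. Since $G\to0$, for large $T$ we have
\begin{equation}\label{eq:equiv}
 G\simeq Q^*+Z^* .
\end{equation}

\emph{Step 3: doubling the time.} Lemma~\ref{lem:alpha} and Proposition~\ref{prop:loc} give
\[ \alpha\les G^{(\beta-1)/2}\leq G^{1/4+\varepsilon},\qquad n\les G^{1/4},\qquad N\les G^{3/8}. \]
The error in \eqref{eq:Zblock} is therefore $O(G^{1+\varepsilon}+G^{9/8})$, and
\begin{equation}\label{eq:Zstep}
 Z(2T)\leq\tfrac1{16}Z(T)+CG^{1+\varepsilon}.
\end{equation}
Next, $2T+\pi\leq3T$. So \eqref{eq:delta} and \eqref{eq:weight} give
\[ \int_T^{2T}\!\!\int\bigl(U(\tau)+U(\tau+\pi)\bigr)\delta^2\,d\mu\,d\tau
   \les\iint k(T\rho)\,y^2\les\alpha N^2\les G^{1+\varepsilon}. \]
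Also $\int_T^{2T}M\,d\tau\les TG$. Hence, by \eqref{eq:R},
\[ \int_T^{2T}\Bigl(|R|+\frac m\tau\Bigr)d\tau\les Z^*+\eta G,\qquad\eta=\eta(T):=G^\varepsilon+\frac1T . \]
Because $\beta\leq2$, \eqref{eq:Qprop} implies
\[ \frac d{d\tau}(\tau^\beta Q)\leq\beta\tau^{\beta-1}(\overline M-M)+C\tau^\beta\Bigl(|R|+\frac m\tau\Bigr). \]
The weight $\tau^{\beta-1}$ is increasing and $M\geq0$. Fubini's theorem therefore gives
\[ \int_T^{2T}\tau^{\beta-1}(\overline M-M)\,d\tau\leq(2T)^{\beta-1}\int_{2T}^{2T+\pi}M\,d\tau\les T^{\beta-1}G . \]
We conclude that
\begin{equation}\label{eq:Qstep}
 Q(2T)\leq2^{-\beta}Q(T)+C_1\bigl(Z^*(T)+\eta G\bigr).
\end{equation}

\emph{Step 4: iteration.} The functions $G$, $Z^*$ and $\eta$ are nonincreasing. So \eqref{eq:Zstep} and \eqref{eq:Qstep} remain valid with $Z^*$ and $Q^*$ in place of $Z$ and $Q$. Choose $\Lambda\geq1$ with $C_1+\Lambda/16\leq\Lambda/4$, and let $\Phi:=Q^*+\Lambda Z^*$. Using $2^{-\beta}\geq1/4$ and \eqref{eq:equiv}, we obtain
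\[ \Phi(2T)\leq2^{-\beta}\bigl(1+C\eta(T)\bigr)\Phi(T) \]
for all large $T$. Since $\eta\to0$ and $\beta>1$, this first shows that $\Phi(T)\les1/T$. But then $\sum_j\eta(2^j)<\infty$, and the same inequality gives $\Phi(T)\les T^{-\beta}$. By \eqref{eq:equiv} this is the assertion.
\end{proof}

It remains to return to the original variables. We use two known facts about the linear equation $(\d_t^2-\Delta+1)v=h$ on $\R\times\R^3$.

The first is the Strichartz estimate \cite{Brenner,GV-decay}. If $3<d<\infty$, $1/q=3/(2d)$ and $1/\ell=1/2-1/d$, then on any interval $[t_1,t_2]$
\begin{equation}\label{eq:str}
 \|v\|_{L^q_tL^\ell_x}+\|(v,\d_tv)\|_{L^\infty_t(H^1\times L^2)}
 \les\|(v,\d_tv)(t_1)\|_{H^1\times L^2}+\|h\|_{L^1_tL^2_x}.
\end{equation}

The second concerns functions supported in $r\leq t-1$; see \cite{Klainerman} and \cite[Ch.~VII]{Hoermander}. Let $\Sigma_\tau$ be the hyperboloid $t=(\tau^2+|x|^2)^{1/2}$, parametrized by $x$ and equipped with the measure $dx$. The boosts $L_j=t\d_j+x_j\d_t$ commute with the linear equation, and on $\Sigma_\tau$ they act as $t\,\d/\d x_j$. The energy flux through $\Sigma_\tau$ is
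\[ E_\tau(v)=\int_{\Sigma_\tau}\Bigl(v^2+\sum_j\bigl(t^{-1}L_jv\bigr)^2+\bigl(\tau t^{-1}\d_tv\bigr)^2\Bigr)dx, \]
and one has
\begin{equation}\label{eq:kl}
 \frac d{d\tau}E_\tau(v)^{1/2}\leq\|h\|_{L^2(\Sigma_\tau)},\qquad
 \sup_{\Sigma_\tau}t^{3/2}|v|\les\sum_{|J|\leq2}\|L^Jv\|_{L^2(\Sigma_\tau)},
\end{equation}
where $L^J$ runs over products of at most two boosts.

\begin{Cor}\label{cor:decay}
Under the assumptions of Theorem~\ref{thm:bound}, the estimates \eqref{eq:decay} and \eqref{eq:scatter} hold. If the data are not zero, then also
\[ \liminf_{t\to\infty}\,t^{3/2}\|\phi(t)\|_{L^\infty}>0 . \]
\end{Cor}

\begin{proof}
\emph{The potential.} For $r\geq t/2$, \eqref{eq:strauss} gives $U\les t^{-(p-1)}$, which is integrable in $t$. For $r\leq t/2$ we have $\tau\simeq t$ and $s\simeq r$. There Theorem~\ref{thm:bound} and \eqref{eq:pt1} give
\[ U\les\min\bigl\{t^{-\beta/2}r^{-1/2},\ t^{-\beta/4}r^{-1}\bigr\}^{p-1}. \]
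For $3/(p-1)<d<6/(p-1)$ and $1/q=3/(2d)$ it follows that
\[ \|U(t)\|_{L^d(r\leq t/2)}\les t^{-\beta(\beta/2-1/q)} . \]
The right-hand side lies in $L^{q'}$, with $1/q'=1-1/q$, if $\beta(\beta/2-1/q)>1-1/q$. At the endpoint $d=6/(p-1)$ we have $1/q=\beta/6$, and this condition reads $(2\beta-3)(\beta+2)>0$. It therefore holds for some $d>3$ slightly below the endpoint. With this $d$,
\[ U\in L^{q'}_tL^d_x+L^1_tL^\infty_x\qquad\text{on }[t_0,\infty)\times\R^3 . \]

\emph{One boost.} The functions $v=\phi$ and $v=L_j\phi$ solve the linear equation with $h=-Uv$ and $h=-pUv$ respectively. By H\"older's inequality, the last term of \eqref{eq:str} can be absorbed on the left once $t_1$ is large. Hence the energy of $v$ is bounded and $h\in L^1_tL^2_x$. The energy identity between $\{t=t_0\}$ and $\Sigma_\tau$ then shows that $E_\tau(v)\les1$.

Let $\nabla$ denote the gradient in $x$ of the restriction to $\Sigma_\tau$, with components $t^{-1}L_j$. The bound on $E_\tau(L_j\phi)$ gives
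\[ \|\nabla\phi\|_{L^2(\Sigma_\tau)}+\|\nabla^2\phi\|_{L^2(\Sigma_\tau)}\les\tau^{-1}. \]
Agmon's inequality $\|\phi\|_\infty^2\les\|\nabla\phi\|_2\|\nabla^2\phi\|_2$ on $\R^3$ now yields
\begin{equation}\label{eq:oneovertau}
 \|\phi\|_{L^\infty(\Sigma_\tau)}\les\tau^{-1}.
\end{equation}

\emph{Two boosts.} Let $\E(\tau):=\sum_{|J|\leq2}E_\tau(L^J\phi)^{1/2}$. On $\Sigma_\tau$ an integration by parts gives
\[ \int(L_j\phi)^4\,dx=-\int\phi\,\Bigl(3(L_j\phi)^2L_j^2\phi+\frac{x_j}t(L_j\phi)^3\Bigr)dx, \]
so that $\|L_j\phi\|_{L^4}^2\les\|\phi\|_{L^\infty}\E$. For $|J|\leq2$ we also have
\[ |L^Jf(\phi)|\les U|L^J\phi|+|\phi|^{p-2}\sum_j|L_j\phi|^2 . \]
The first inequality in \eqref{eq:kl} therefore gives
\begin{equation}\label{eq:Egrow}
 \frac{d\E}{d\tau}\les\|\phi\|_{L^\infty(\Sigma_\tau)}^{p-1}\,\E .
\end{equation}
By \eqref{eq:oneovertau} and $p>2$, $\E$ is bounded. The second inequality in \eqref{eq:kl} proves \eqref{eq:decay} for $\tau\geq t_0$. The remaining part of the support is compact.

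\emph{Scattering and sharpness.} From \eqref{eq:decay} we get $\|f(\phi(t))\|_{L^2}\les t^{-\beta}$, and Duhamel's formula gives $\phi_+$ and \eqref{eq:scatter}. The potential energy tends to zero, so the free energy of $\phi_+$ equals $E$. If $E>0$, the Riemann-Lebesgue lemma shows that $\|\phi_+(t)\|_{L^2}$ has a positive limit. The same is then true of $\|\phi(t)\|_{L^2}$. As $\phi(t)$ is supported in a ball of radius $t$, the lower bound follows.
\end{proof}

\begin{Cor}\label{cor:open}
Let $2<p\leq7/3$. In the space of all data in $H^3\times H^2$ supported in $r\leq t_0-1$, radial or not, there is an open set which contains all radial data and on which \eqref{eq:decay} and \eqref{eq:scatter} hold.
\end{Cor}

\begin{proof}
The derivation of \eqref{eq:Egrow} used no symmetry. Combined with \eqref{eq:kl}, it gives
\[ \frac{d\E}{d\tau}\leq C_0\,\tau^{-\beta}\E^p \]
for every solution with such data, where $C_0$ depends only on $p$. Consequently $\E$ is bounded as soon as
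\begin{equation}\label{eq:crit}
 C_0\,\frac{p-1}{\beta-1}\,T^{1-\beta}\,\E(T)^{p-1}<1
\end{equation}
for some $T\geq t_0$. In that case \eqref{eq:decay} and \eqref{eq:scatter} follow as before.

On bounded time intervals the solution depends continuously on the data in $H^3\times H^2$. So $\E(T)$ is a continuous function of the data, and \eqref{eq:crit} is an open condition. For radial data $\E$ is bounded, and \eqref{eq:crit} holds for large $T$.
\end{proof}

\section{Discussion}

The power $p=2$ is the Strauss exponent for the Klein-Gordon and Schr\"odinger equations in three dimensions, and the condition $p>2$ enters the proof in several places. It makes $f$ twice differentiable. It turns the radial bound $|\phi|\les1/r$ into a short-range bound on the potential $U$. Through $\beta>3/2$, it makes the errors in Step 3 superlinear and the potential in \eqref{eq:str} admissible. By analogy with \cite{TY} one expects scattering in the energy space for $5/3<p\leq2$ as well, but our argument does not reach that range.

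Spherical symmetry plays no role in the monotonicity \eqref{eq:H} or in the cancellation behind Proposition~\ref{prop:Q}. It is needed to know in advance where $U$ can be large, so that a Morawetz estimate centered on the axis applies. Without symmetry one would need another way to bound the time integrals of $\int Uy^2\,d\mu$ and of the error in \eqref{eq:Z} before any decay rate is known.

Finally, the constants in \eqref{eq:decay} and \eqref{eq:scatter} are not explicit. The time at which the iteration begins comes from the qualitative decay in Lemma~\ref{lem:alpha}, and we have not estimated it in terms of the size of the data.

\end{document}
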